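\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{defi}{\textbf{Definition}}[section]
\newtheorem{theo}[defi]{\textbf{Theorem}}
\newtheorem{lemma}[defi]{\textbf{Lemma}}
\newtheorem{prop}[defi]{\textbf{Proposition}}
\newtheorem{coro}[defi]{\textbf{Corollary}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\hgt}{{\rm ht}}
\newcommand{\pos}{{\rm pos}}
\newcommand{\Bad}{{\rm Bad}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\FF}{\mathcal{FF}}
\newcommand{\pf}{\noindent{\it Proof : }}
\newcommand{\qed}{$\square$\medskip}
\title{One-ended Groups of Fully Irreducible Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize
\begin{center} {\bf Abstract. } By constructing an analogue of subsurface distances for free groups, we prove that a one-ended finitely presented group has, up to conjugacy, finitely many copies in $\Out(F_n)$ whose non-trivial elements are fully irreducible.
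\end{center}}

\vskip .5cm

The following finiteness theorem holds in mapping class groups.

\begin{theo}(Bowditch \cite{B09,B17}, Dahmani--Fujiwara \cite{DF})

Let $S$ be a compact orientable surface and $G$ a one-ended finitely presented group. Up to conjugacy, $Mod(S)$ has only finitely many subgroups isomorphic to $G$ whose non-trivial elements are all pseudo-Anosov.
\end{theo}

It descends from Thurston's theorem on surface subgroups of hyperbolic $3$-manifold groups (\cite{Thur} 8.8.6). Gromov \cite{Gro} and Delzant \cite{Del} extended that theorem to hyperbolic groups, and Dahmani \cite{Dah} to relatively hyperbolic groups. Dahmani observed that his method stops short of $Mod(S)$, because the curve graph is not fine. Theorem 0.1 overcomes this with the finiteness properties of the curve graph that come from the work of Masur and Minsky \cite{MM}.

We consider here the next case, the outer automorphism group of a free group $F_n$.

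\medskip
{\bf Definition :} An element of $\Out(F_n)$ is \emph{fully irreducible} if none of its positive powers fixes the conjugacy class of a proper non-trivial free factor. A subgroup is \emph{purely irreducible} if all its non-trivial elements are fully irreducible.

\begin{theo}\label{main}
Let $n\geq 3$, and let $G$ be a one-ended finitely presented group. Up to conjugacy, $\Out(F_n)$ has only finitely many purely irreducible subgroups isomorphic to $G$.
\end{theo}

In particular, for given $n$ and $g\geq 2$, there are finitely many isomorphism classes of extensions of $F_n$ by the closed surface group of genus $g$ with injective, purely irreducible monodromy. Pseudo-Anosov maps of a once-punctured surface induce fully irreducible automorphisms, so examples can be obtained by lifting the surface groups of Kent and Leininger \cite{KL} to suitable branched covers.

Dahmani's theorem allows parabolic elements in the image. It only asks that the image be non-parabolic, and that the morphism not factor through a splitting over a finite or parabolic subgroup. The corresponding statement for $\Out(F_n)$, with ``reducible'' in place of ``parabolic'', is false.

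\begin{theo}\label{counter}
For $n\geq 4$, there is a finitely presented group with Serre's property (FA) that has infinitely many pairwise non-conjugate images in $\Out(F_n)$, each containing a fully irreducible element.
\end{theo}

The proof of Theorem \ref{main} has two halves. The first bounds the displacement of generators in the free splitting graph. For this we use a general theorem of Bowditch on acylindrical actions \cite{B17}. The action of $\Out(F_n)$ on this graph is not acylindrical \cite{HM19}, but we show that its purely irreducible subgroups act acylindrically, with uniform constants. For the related questions about the free factor graph, see \cite{Vog,HM26}.

The second half passes from a bound in this locally infinite graph to a bound in the group. For surfaces, this is the role of subsurface projections. The subfactor projections of Bestvina and Feighn \cite{BF2} are not enough here: they do not see the automorphism $c\mapsto cw$ as large, however long the word $w$ in the other letters is. We introduce instead a \emph{crossing depth} $\delta_A$ for each free factor $A$. It is defined from the crossing relation underlying Guirardel's core \cite{Gui}, and for cyclic $A$ it is a variant of the relative twisting of Clay and Pettet \cite{CP}. These depths satisfy a triangle inequality and a bounded geodesic image property, and together they determine a marked graph up to finite ambiguity. This is the main new tool.

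Section 1 is devoted to crossing depth, and Section 2 to acylindricity. Theorem \ref{main} is proved in Section 3, and Theorem \ref{counter} in the appendix.

\section{Free splittings and crossing depth.}

\subsection{Definitions}

We fix $F=F_n$ with $n\geq 3$. A constant is \emph{uniform} if it depends only on $n$. A \emph{factor} is a non-trivial free factor of $F$, possibly $F$ itself. An element is \emph{simple} if it is non-trivial and lies in a proper factor.

A \emph{splitting} is a minimal simplicial $F$-tree with trivial edge stabilizers and no global fixed point. It is a \emph{free tree} if the action is free. Edges of a free tree are understood after erasing the vertices of valence two, so they form at most $3n-3$ orbits. The ends of a free tree are identified with $\partial F$. A \emph{line} is a pair of distinct points of $\partial F$, and can be drawn in any free tree. We write $T_A$ for the minimal subtree of a subgroup $A$ in $T$. If $T$ has a metric, $|g|$ is the translation length of $g$, and $\vol\, T$ is the total length of $T/F$.

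The graph $\FS$ has a vertex for each splitting, and an edge when one splitting collapses onto another. The graph $\FF$ has a vertex for each conjugacy class of proper factors, and an edge for each inclusion. The coarse map $\pi:\FS\to\FF$ sends a splitting to the factors that are elliptic in one of its collapses.

A \emph{morphism} of metric free trees is an equivariant map that is isometric on the edges of some subdivision. It is \emph{foldable} if at every point there are two directions with distinct images.

\begin{theo}(Folding paths)\cite{HM13,BF1,BF2,KR}\label{known}

1. The graphs $\FS$ and $\FF$ are hyperbolic, and $\pi$ is coarsely Lipschitz.

2. A foldable morphism $U\to V$ determines a \emph{folding path} of free trees $U_t$ from $U$ to $V$, and it factors as $U\to U_t\to V$. The images of this path in $\FS$ and in $\FF$ are reparametrized quasi-geodesics with uniform constants.

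3. If $U_0\to\dots\to U_m$ are morphisms and each $U_j\to U_m$ is foldable, then the $U_j$ lie, in this order, on a reparametrized quasi-geodesic of $\FS$ with uniform constants.
\end{theo}

The third point is the case of the liberal folding paths of the appendix of \cite{BF2}.

\begin{lemma}(Uniqueness of lifts)\label{bcc}

Let $u:U\to V$ be a morphism. If two segments of $U$ are mapped isometrically onto the same segment, they coincide except within distance $\vol\,U$ of their ends.
\end{lemma}

\pf Call them $[a,b]$ and $[a',b']$, with $u(a)=u(a')$ and $u(b)=u(b')$. A point of $[a,b]\setminus[a',b']$ lies in $[a,a']$ or in $[b,b']$. By bounded cancellation (\cite{BFH} Lemma 3.1), the images of these two segments stay within $\vol\,U$ of $u(a)$ and $u(b)$ respectively. \qed

\subsection{Crossing depth}

An edge of a free tree divides $\partial F$ into two clopen \emph{half-spaces}. Two edges, in two free trees, \emph{cross} if each half-space of one meets each half-space of the other. A finite set $\Sigma\subset F$ \emph{fills} a factor $A$ if $1\in\Sigma$ and $A$ is the smallest free factor containing $\Sigma$.

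\begin{defi}(Crossing depth)

Let $x,y$ be free trees and $A$ a factor. We define $\delta_A(x,y)$ as the supremum of the integers $k$ for which there are an edge $e$ of $x$, an edge $e'$ of $y$, and sets $\Sigma_1,\dots,\Sigma_k$ filling $A$, such that
$$ e \hbox{ crosses } ge' \hbox{ for all } g\in \Sigma_1\Sigma_2\cdots\Sigma_k .$$
It is $0$ if there is no such $k\geq 1$.
\end{defi}

This number is symmetric in $x$ and $y$, as one sees by taking inverses. It depends only on the conjugacy class of $A$, and it is equivariant under $\Out(F)$.

Let $e$ be an edge with half-spaces $P,P'$, and let $y$ be a free tree. We denote by $C_y(e)$ the intersection of the convex hulls of $P$ and $P'$ in $y$. It is empty only if $P$ is a half-space of $y$. Otherwise it is a finite subtree, whose edges are the edges of $y$ crossing $e$. For an edge outside $C_y(e)$, the half-space facing away from $C_y(e)$ is contained in $P$ or in $P'$. It follows that if $e$ crosses $e''$, and $C_y(e)$, $C_y(e'')$ are non-empty, then these two subtrees meet.

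\begin{lemma}(Triangle inequality)\label{tri}

For all free trees $x,y,z$, one has $\delta_A(x,z)\leq\delta_A(x,y)+\delta_A(y,z)+2$.
\end{lemma}

\pf Let $e$ in $x$ cross $ge''$, with $e''$ in $z$, for all $g\in\Sigma_1\cdots\Sigma_k$. If $e$ or $e''$ has the same half-spaces as an edge of $y$, one of the two depths on the right is at least $k$. So assume that $C=C_y(e)$ and $C''=C_y(e'')$ are non-empty. Put $i=\delta_A(x,y)+2$; we may assume $k>i$.

Suppose that the subtrees $g^{-1}C$, for $g\in\Sigma_1\cdots\Sigma_i$, have a common vertex $v$. Take $s\neq 1$ in $\Sigma_i$, and an edge $\varepsilon$ of $[v,sv]$. Then $g\varepsilon\subset C$ for all $g\in\Sigma_1\cdots\Sigma_{i-1}$. This gives $\delta_A(x,y)\geq i-1$, which is false.

By Helly's theorem, two of these subtrees are therefore disjoint. For $h\in\Sigma_{i+1}\cdots\Sigma_k$, the subtree $hC''$ meets both, so it contains the segment joining them. An edge of this segment shows that $\delta_A(y,z)\geq k-i$. \qed

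\begin{lemma}(Bounded geodesic image)\label{bgi}

If two free trees $x,y$ are joined in $\FS$ by a path of length $m$, and $A$ is elliptic at no vertex of this path, then $\delta_A(x,y)\leq 2m$.
\end{lemma}

\pf For each vertex of the path, choose a free tree collapsing onto it. Two consecutive such trees have a common collapse, which is a vertex of the path. By Lemma \ref{tri}, it is enough to show that $\delta_A(x,y)=0$ when $x$ and $y$ collapse onto a splitting $\sigma$ in which $A$ is not elliptic.

Suppose that $e$ crosses $ge'$ for all $g$ in a set $\Sigma$ filling $A$. An edge surviving in $\sigma$ crosses no edge of $x$ or $y$. Hence $e$ and $e'$ are collapsed to vertices $v$ and $v'$. An edge of $\sigma$ between $v$ and $gv'$ would prevent $e$ from crossing $ge'$. So $\Sigma$ fixes $v'$. But the stabilizer of $v'$ in $A$ is a proper free factor of $A$, a contradiction. \qed

\begin{lemma}(Properness)\label{proper}

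Given $x$ and $k$, there are finitely many free trees $y$ such that $\delta_A(x,y)<k$ for all factors $A$.
\end{lemma}

\pf Call a segment of $x$ \emph{deep} if there are an edge $e$ and sets $\Sigma_1,\dots,\Sigma_k$ filling a common factor, such that the segment contains $ge$ for all $g\in\Sigma_k\cdots\Sigma_1$. We claim that every long enough segment is deep.

If not, the lines containing no deep segment form a non-empty closed invariant set. Choose $\ell$ in a minimal closed invariant subset. Every segment $J\subset\ell$ then has infinitely many translates in $\ell$. Let $A(J)$ be the smallest factor containing all $g$ with $gJ\subset\ell$. It decreases as $J$ grows, so it equals a fixed factor $A$ for all $J$ containing some $J_0$. Inductively, choose $\Sigma_j$ filling $A$ and a segment $J_j\subset\ell$ containing $\Sigma_jJ_{j-1}$. Then $J_k$ is deep, and the claim follows.

For $y$ as in the statement and $e'$ an edge of $y$, the subtree $C_x(e')$ contains no deep segment. Its diameter is therefore bounded. A half-space of $e'$ is either a half-space of $x$, or a union of half-spaces of edges leaving $C_x(e')$. So only finitely many orbits of clopen sets can occur. The tree $y$ is determined by its set of half-spaces. \qed

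\begin{lemma}(Monotone paths)\label{mono}

Let $x,y$ be free trees. There is a folding path, from a free tree obtained by collapsing a forest in $y$, to $x$, such that every tree $z$ on it satisfies $\delta_A(z,y)\leq\delta_A(x,y)$ for all $A$.
\end{lemma}

\pf Give the edges of $x$ length $1$. Consider the equivariant maps $y\to x$ sending vertices to vertices and edges to segments. Let $f_0$ be one that minimizes the sum, over the orbits of edges, of the lengths of the images. A \emph{half-tree} is a component of the complement of an open edge. We first find a minimizer $f$ with the following property.
\begin{itemize}
\item[$(*)$] If $K\subset y$ and $H\subset x$ are half-trees with $\partial K\subset\partial H$, then $f(K)\subset H$.
\end{itemize}

For a vertex $v$ of $y$, consider the half-trees $H$ of $x$ such that $\partial K\subset\partial H$ for some half-tree $K$ containing $v$. Such a $K$ contains all the directions at $v$ but one, and there are at least three directions. So these $H$ meet pairwise, and they cannot shrink to an end. Their intersection is thus a non-empty subtree. Let $f(v)$ be the projection of $f_0(v)$ on it. Then $(*)$ holds.

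Fix an edge $\varepsilon$ of $x$. Colour the vertices of $y$ by the side of $\varepsilon$ to which $f_0$ sends them, and colour the ends likewise. The maximal half-trees of $y$ whose ends all have the same colour are disjoint. Passing from $f_0$ to $f$ gives each of them the colour of its ends, and changes nothing else. When this modifies a half-tree, it removes at least one two-coloured edge inside it, and creates at most one at its root. So the number of edges whose image contains $\varepsilon$ does not increase, and $f$ is a minimizer.

Collapse the edges of $y$ that $f$ sends to points, and pull back the metric. We get a morphism. It is foldable, since otherwise moving the image of a vertex along the common direction would shorten $f$.

Let $z$ be on its folding path, and let $\varepsilon'$ be an edge of $z$. Choose an interior point of $\varepsilon'$ whose image is interior to an edge $\varepsilon$ of $x$. Let $e$ be an edge of $y$ crossing $\varepsilon'$. The image in $z$ of each half-tree $K$ of $e$ contains the chosen point. So $f(K)$ meets both sides of $\varepsilon$, and by $(*)$, $\partial K$ meets both half-spaces of $\varepsilon$. Thus every edge of $y$ crossing $\varepsilon'$ crosses $\varepsilon$. \qed

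\section{Acylindricity for purely irreducible groups.}

The aim of this section is to prove that purely irreducible groups act acylindrically on $\FS$ (Theorem \ref{acyl}). We study the attracting lamination of one fully irreducible element $\varphi$, with constants independent of $\varphi$.

Three ideas are borrowed. Filling properties of long paths were used by Handel and Mosher to bound translation lengths in $\FS$ from below (see \cite{HM26}). Controlling automorphisms through boundedly many branching words comes from symbolic dynamics \cite{CK,EM}. The last step imitates H\"older's theorem on Archimedean groups.

\subsection{Scales of a train track}

Represent $\varphi$ by an irreducible train track map on a graph with no vertex of valence one or two \cite{BH}. Let $T$ be the universal cover, $f:T\to T$ a lift, and $\Phi\in\Aut(F)$ the automorphism such that $fg=\Phi(g)f$. Choose the metric for which $f$ stretches all edges by the same factor $\lambda$. Then $f^k$ is a foldable morphism from a rescaling of $\varphi^kT$ to $T$.

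A segment of $T$ is \emph{admissible} if it lies in a translate of some $f^k(e)$, with $e$ an edge. We write $|J|$ for the length of a segment $J$.

\begin{lemma}(Scales)\label{scales}

There is a uniform $q$, with $\lambda^q\geq 1000n$, such that the numbers $r_k=\lambda^{qk}\vol\,T$ have the following properties for all $k\geq 0$.

1. There is a morphism $V_k\to T$, sending edges isometrically to edge paths, through which every admissible segment lifts isometrically. The edges of $V_k$ have length at least $r_k$, and $\vol\,V_k\leq r_{k+1}/1000$.

2. Let $J'$ be admissible, with $|J'|\geq r_{k+1}$. Then $J'$ contains a translate of every admissible segment of length at most $r_k$. Moreover, $F$ is generated by the elements $g$ such that $|gJ'\cap J'|\geq r_k$.

3. If such a $J'$ lies on the axis of $g\neq 1$, then $|g|>r_k$. Hence two distinct translates of $J'$ in a common segment have midpoints more than $r_k$ apart.

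4. There is a primitive $z_0$, represented by a loop crossing each edge of $T/F$ at most twice, such that $z_k=\Phi^{qk}(z_0)$ satisfies $|z_k|\leq 2r_k$. For $k\geq 1$, the axis of $z_k$ is a concatenation of admissible segments of length at least $r_{k-1}$, at most $6n$ per period.
\end{lemma}

\pf Say that a turn is \emph{taken} if it is admissible. The transition matrix is primitive, and at each vertex the taken turns form a connected graph on the set of directions (\cite{BFH} \S 2, \cite{Kap} \S 4). The set of orbits of turns occurring in the paths $f^k(e)$ increases with $k$. It is constant as soon as two successive values agree. A primitive matrix of bounded size has a positive power of bounded exponent. So there is a uniform $p$ such that each $f^p(e)$ contains a translate of every taken turn, and crosses each orbit of edges at least $1000n$ times.

Put $\rho_j=\lambda^{pj}\vol\,T$ and $q=3p$, so that $r_k=\rho_{3k}$. The segments $f^{pj}(e)$ have length between $1000n\rho_{j-1}$ and $\rho_j$. The first point holds for the morphism given by $f^{p(3k+1)}$.

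An admissible segment of length at most $r_k$ lies in the image under $f^{p(3k+1)}$ of two edges forming a taken turn. It therefore has a translate in every $f^{p(3k+2)}(e)$, and $J'$ contains a translate of one of these. By connectedness of the graphs of taken turns, $F$ is generated by the $g$ such that $f^p(e)$ and $gf^p(e)$ share an edge. Applying $f^{p(3k+1)}$ completes the second point.

Suppose that $J'$ lies on the axis of $g\neq1$ and that $|g|\leq r_k$. Then $F$ is generated by elements $h$ such that the axes of $g$ and $hgh^{-1}$ share a segment of length $|g|$. As the action is free, $hgh^{-1}=g^{\pm1}$. So $F$ preserves a line, which is absurd. The second assertion of the third point follows, because no element reverses a segment.

For the last point, take a legal loop that is an embedded circle, a figure eight or a barbell (\cite{BF1} \S 2). \qed

\subsection{Special points and cycles}

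\begin{defi}(Special points)

A point $p$ of an admissible segment $I$ is \emph{$k$-special} if $I$ extends at least $r_k$ on each side of $p$, and there is an admissible $I'$, containing $p$ in its interior, such that $I\cap I'$ has length at least $r_k$ and has $p$ as an endpoint. The \emph{germ} at $p$ is the subsegment of $I$ of radius $r_{k-2}$ centered at $p$, oriented so that $I\cap I'$ comes before $p$.
\end{defi}

\begin{lemma}(Few germs)\label{germs}

There is a uniform $B$ such that, for each $k\geq 2$, the germs of $k$-special points fall into at most $B$ orbits.
\end{lemma}

\pf Build a directed graph labelled by oriented edges of $T/F$. Take a vertex $v_e$ for each oriented edge $e$ of $V_{k-1}/F$. For each reduced path $ee'$, add a directed path from $v_e$ to $v_{e'}$ spelling the image of $e'$. Every vertex has an outgoing edge, and the number of edges minus the number of vertices is at most $b=36n^2$. Every vertex also has a well-defined \emph{past}: the last portion, of length $r_{k-1}$, of what is read on any long path ending there.

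Identify repeatedly two edges with the same origin and the same label. The three properties persist. In the final graph, a path is determined by its origin and its label, and the out-degrees $d(v)$ satisfy $\sum (d(v)-1)\leq b$.

Let $p,I,I'$ be as in the definition. By Lemma \ref{bcc}, lifts of $I$ and $I'$ to $V_{k-1}$ share an edge $e$ before $p$. Starting from $v_e$, they spell the same word up to $p$, and then different letters. So $p$ corresponds to one of the at most $b$ vertices with $d(v)\geq 2$. The past of this vertex gives the first half of the germ. The path spelling the second half visits no vertex twice, by Lemma \ref{scales}(3) applied to the past. There are at most $\prod d(v)\leq 2^b$ such paths from a given vertex. \qed

\begin{defi}(Cycles)

Let $i<j$ and $y\neq 1$. An \emph{$(i,j)$-cycle} for $y$ is a sequence of admissible segments $I_0,\dots,I_m=yI_0$ of length $2r_j$, with $1\leq m\leq 6n$. Consecutive segments must have midpoints at most $r_i$ apart, and an intersection of length at least $r_j/2$.
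\end{defi}

The intersection of consecutive segments comes within $r_i$ of both midpoints. So truncating the segments gives an $(i',j')$-cycle whenever $i\leq i'<j'\leq j$.

\begin{lemma}(No simple cycles)\label{cycles}

There is a uniform $D$ such that no simple element has an $(i,i+D)$-cycle, for any $i$.
\end{lemma}

\pf Put $j=i+30n+7$. We first bound uniformly the number of conjugacy classes having an $(i,j)$-cycle.

Extend the cycle by $I_{a+m}=yI_a$. Let $o_a$ be the midpoint of $I_a$, and $p_a$ an endpoint of $I_a\cap I_{a+1}$ closest to $o_a$. There is $k$, with $i<k\leq j-6$, such that no distance $d(o_a,p_a)$ lies strictly between $r_k$ and $r_{k+5}$. Call $a$ a \emph{fork} if $d(o_a,p_a)\leq r_k$. If $a$ is not a fork, $I_a$ and $I_{a+1}$ share the segment of radius $r_{k+5}$ centered at $o_a$.

If there were no fork, $I_0$ and $yI_0$ would share a segment of radius $r_{k+5}/2$ around $o_0$, with $d(o_0,yo_0)\leq r_k$. This contradicts Lemma \ref{scales}(3).

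Let $a<a'$ be consecutive forks. The segments $I_{a+1},\dots,I_{a'}$ share a segment $I$ extending $r_{k+5}/2$ on each side of their midpoints. Both $p_a$ and $p_{a'}$ are $(k+4)$-special on $I$, and they are at most $r_{k+1}$ apart. Their two germs, oriented along $I$ from $p_a$ to $p_{a'}$, determine the distance between them, by Lemma \ref{scales}(3). So the oriented segment $[p_a,p_{a'}]$ lies in one of at most $4B^2$ orbits. The class of $y$ is represented in $T/F$ by a product of at most $6n$ such segments. As $k$ takes boundedly many values, we obtain a uniform bound $N$ on the number of classes.

Put $D=30n+7+N$. The map $f^q$ sends an $(i,j)$-cycle for $y$ to an $(i+1,j+1)$-cycle for $\Phi^q(y)$. If $y$ has an $(i,i+D)$-cycle, the elements $\Phi^{qs}(y)$, for $0\leq s\leq N$, all have $(i+N,i+D)$-cycles. Two of them are conjugate. The smallest factor containing $y$ is then periodic under $\varphi$, so it is $F$. \qed

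\subsection{Heights of factors}

The \emph{height} $\hgt(A)$ of a proper factor is the largest $k$ such that $T_A$ contains an admissible segment of length $r_k$, or $0$ if there is none. The next lemma shows that it is finite. The height of a simple element is defined in the same way with its axis. By Lemma \ref{scales}, $|\hgt(z_k)-k|\leq 1$.

\begin{lemma}(Unfolding along a factor)\label{unfold}

Let $A$ be a proper factor, $k\geq 1$, and $W\subset T_A$ an admissible segment of length $r_{k+2}$. There is a morphism $u:U\to T$, injective on $U_A$, with $r_k/2\leq\vol\,U\leq r_k$, such that the translates of the lift of $W$ to $U_A$ cover $U$. In particular $T_A/A$ has total length at least $r_k/2$.
\end{lemma}

\pf Attach loops to $T_A/A$ so that its immersion in $T/F$ extends to a homotopy equivalence, simplicial after subdivision. Perform Stallings folds one pair of edges at a time, deleting the edge at any vertex of valence one that appears. We get a sequence of morphisms to $T$, all injective on the minimal subtree of $A$, and ending with $T$ itself. Each step lowers the volume by at most $2r_0$.

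Let $U$ be a tree of the sequence with $\vol\,U\leq r_k$, and let $\tilde W$ be the lift of $W$. By Lemma \ref{scales}(2) and Lemma \ref{bcc}, $F$ is generated by elements $g$ such that $g\tilde W$ meets $\tilde W$. So the union of the translates of $\tilde W$ is connected, and equals $U$ by minimality. This fails for the initial tree, where the attached loops are not covered. The first tree of volume at most $r_k$ is therefore suitable. \qed

\begin{prop}(Height is Lipschitz)\label{lip}

There is a uniform $c_0$ such that $\hgt(z)\geq\hgt(A)-c_0$ for every proper factor $A$ and every $z\neq 1$ in $A$. In particular $\hgt$ is $c_0$-Lipschitz on $\FF$.
\end{prop}

\pf Put $E=D+5$ and $j=\hgt(A)-3$. We may assume $j>3nE+1$. Take an admissible $W\subset T_A$ of length $r_{j+3}$, and apply Lemma \ref{unfold} to its central subsegment $W'$ of length $r_{j+2}$. Every edge of $U$ has a translate contained in $\tilde W$, so it maps isometrically onto an admissible segment.

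Choose $i$ between $j-1-3nE$ and $j-1-E$ such that every edge of $U$ is either \emph{short}, of length at most $r_i$, or \emph{long}, of length at least $r_{i+E}$. The longest edge has length at least $r_j/6n$, so it is long. If the axis of $z$ in $U$ contains a long edge, then $\hgt(z)\geq i+E$, which is the desired bound. We assume that it does not, and construct a forbidden cycle.

Let $Y$ be a component of the union of the short edges. Its stabilizer $Z$ is trivial or a proper factor, and $Y/Z$ has total length at most $3nr_i$. We claim that a translate of $\tilde W$ meets $Y$ in a segment of length less than $r_{i+4}$. This is clear if $Z$ is trivial. Otherwise $u(Y)$ is a $Z$-invariant subtree. It lies within $3nr_i$ of $T_Z$, and $T_Z/Z$ has total length less than $r_{i+1}/2$. By Lemma \ref{unfold}, $T_Z$ contains no admissible segment of length $r_{i+3}$. This proves the claim.

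We can thus choose a segment $X$, with $\tilde W'\subset X\subset\tilde W$, that begins and ends with a long edge. Every long edge lies in a translate of $X$. By Lemma \ref{scales}(2), Lemma \ref{bcc} and the claim, $F$ is generated by elements $g$ such that $gX$ and $X$ share a long edge.

Now let $Y$ be the component containing the axis of $z$, so that $Z\neq 1$. Consider the graph whose vertices are the long edges adjacent to $Y$, two of them being joined if a translate of $X$ contains both. This graph is connected. Otherwise, divide its components into two classes, and give each long edge of $U$ the class of the branch of $U\setminus Y$ containing it. The long edges of any translate of $X$ would all have the same class, contradicting the previous paragraph.

The group $Z$ acts freely on the vertices of this graph, with at most $6n$ orbits. So there is a path $e_0,\dots,e_m=ye_0$ with $1\neq y\in Z$ and $m\leq 6n$. Extend it periodically. The segment of $U$ beginning with $e_{a-1}$ and ending with $e_a$ has admissible image. In this image, let $I_a$ be the segment of radius $r_{i+E-1}$ centered at the image of the point $e_a\cap Y$. By the claim, the $I_a$ form an $(i+4,i+4+D)$-cycle for the simple element $y$. This contradicts Lemma \ref{cycles}. \qed

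\begin{coro}(Axes)\label{axes}

There is a uniform $\tau>0$ such that $\varphi$ has translation length at least $\tau$ in $\FF$ and in $\FS$. The trees $\varphi^kT$, for $k\in\mathbb Z$, lie in order on a reparametrized quasi-geodesic of $\FS$ with uniform constants, which we call the \emph{axis} of $\varphi$.
\end{coro}

\pf The distance in $\FF$ from $\langle z_0\rangle$ to $\varphi^{qk}\langle z_0\rangle$ is at least $(k-2)/c_0$. The rest follows from Theorem \ref{known}. \qed

\subsection{Automorphisms that almost preserve the axis}

A line of $T$ is a \emph{leaf of order $m$} if its subsegments of length $r_m$ are admissible. For an oriented line $\ell$ and $\xi,\eta\in\partial F$, let $d_\ell(\xi,\eta)$ be the signed distance in $T$ from the projection of $\xi$ on $\ell$ to that of $\eta$. The ends of $\ell$ are regarded as projecting to $\pm\infty$.

\begin{lemma}(Transport of leaves)\label{transport}

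For every $K$ there is $c=c(n,K)\geq 1$ with the following property. Let $\psi\in\Out(F)$ move each $\varphi^{qk}T$, for $0\leq k\leq L$, by at most $K$ in $\FS$. Let $\Psi$ be a representative of $\psi$, and $\ell$ a leaf of order $m$, with $c\leq m\leq L-c$. Then $\Psi\ell$ is a leaf of order $m-c$, and for $c\leq k\leq m$,
$$ d_\ell(\xi,\eta)\geq r_k \ \Longrightarrow\ d_{\Psi\ell}(\Psi\xi,\Psi\eta)\geq r_{k-c}. $$
\end{lemma}

\pf The constants $c_1,c_2,c_3$ below depend only on $n$ and $K$. The factor $\langle z_k\rangle$ is uniformly close to $\pi(\varphi^{qk}T)$. So Proposition \ref{lip} gives $|\hgt(\Psi^{-1}z_k)-k|\leq c_1$ for $k\leq L$.

For a segment $J$, let $J^\Psi$ be the intersection of the lines $\Psi\ell'$, where $\ell'$ ranges over the lines containing $J$. It increases with $J$, and $(gJ)^\Psi=\Psi(g)J^\Psi$.

{\bf Claim 1 : } If $J$ is admissible and $|J|\geq r_{c_2}$, then $J^\Psi$ contains an edge.

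Say that $J$ \emph{forces} an edge of a free tree if every line containing $J$ in $T$ contains this edge. Suppose that an admissible $J$, with $|J|\leq r_k$, forces an edge $\varepsilon$ of $x$. Let $x$ and $y$ have a common collapse $\sigma$, and let $J'$ be admissible with $|J'|\geq r_{k+2}$. Then $J'$ forces the edges $g\varepsilon$ for which $gJ\subset J'$, and all edges between them.

By Lemma \ref{scales}(2), the quotients $gg'^{-1}$ of these elements generate $F$. So the edges $g\varepsilon$ are not all collapsed to a single vertex of $\sigma$. Hence $J'$ forces an edge that survives in $\sigma$, and therefore an edge of $y$. We can go from $T$ to $\psi^{-1}T$ in at most $K$ such steps, which proves the claim.

Let $J$ be as in Claim 1, in an oriented line $\ell'$. If $\xi$ projects on $\ell'$ before $J$, the line from $\xi$ to the positive end of $\ell'$ contains $J$. So $\Psi\xi$ projects on $\Psi\ell'$ before $J^\Psi$. The same holds with ``after''. In particular, two such segments of $\ell'$ separated by a vertex have images in the same order, with disjoint interiors.

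{\bf Claim 2 : } If moreover $|J|\leq r_{L-c_1-4}$, then $J^\Psi$ is admissible.

The axis of $z'=\Psi^{-1}z_L$ contains an admissible segment $W$ of length $r_{L-c_1-2}$, and $|z'|>r_{L-c_1-1}$ by Lemma \ref{scales}(3). So $W$ and $z'W$ are separated by a vertex, and $W^\Psi$ covers at most one period of the axis of $z_L$. Its interior contains at most $6n$ of the junctions of Lemma \ref{scales}(4). The segment $W$ contains $6n+1$ translates of $J$ separated by vertices. The image of one of them has no junction in its interior.

{\bf Claim 3 : } If $J$ is admissible of length $r_k$, with $c_3\leq k\leq L-c_3$, then $|J^\Psi|\geq r_{k-c_3}$.

Let $J_1,J_2$ be the initial and terminal portions of $J$ of length $r_{c_2}$. Suppose that a line $\Psi\ell'$ contains $J^\Psi$, and hence $J_1^\Psi$ and $J_2^\Psi$. The ends of $\ell'$ cannot both project after $J_1$, nor both before $J_2$. So $\ell'$ contains $J\setminus(J_1\cup J_2)$.

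Now suppose $|J^\Psi|\leq r_{k'}$, with $k'\leq k$. By Claim 2, $J^\Psi$ lies on the axis of a conjugate of $z_{k'+2}$. It follows that $k-1\leq\hgt(\Psi^{-1}z_{k'+2})\leq k'+2+c_1$. This proves the claim.

The implication of the lemma follows by taking for $J$ a segment of length $r_k$ between the two projections. Finally, cover $\ell$ by segments of length $r_m$, consecutive ones overlapping by half. Their images are admissible, they cover $\Psi\ell$, and consecutive ones overlap by at least $r_{m-1-c_3}$. So $\Psi\ell$ is a leaf of order $m-1-c_3$. \qed

\subsection{An ordered set}

\begin{theo}(Uniform acylindricity)\label{acyl}

For every $R$ there are $L_R$ and $N_R$, depending only on $n$ and $R$, with the following property. In a purely irreducible subgroup of $\Out(F)$, at most $N_R$ elements move both of two given points of $\FS$ by at most $R$, provided that these points are at distance at least $L_R$.
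\end{theo}

\pf Suppose that this fails for some $R$. We get a sequence of purely irreducible groups and of pairs of points, for which both the distance and the number of elements tend to infinity. We fix a non-principal ultrafilter and omit the index of the sequence. Statements are meant for almost every index, and ``bounded'' refers to the ultrafilter. The constants $K,c,c',c'',\epsilon$ depend only on $n$ and $R$.

Let $\varphi$ be one of the given elements, different from $1$. Its translation length in $\FS$ is between $\tau$ and $R$. By hyperbolicity, the two points are close to its axis, in terms of $n$ and $R$. After replacing $T$ by some $\varphi^aT$, all the given elements and their inverses satisfy the hypothesis of Lemma \ref{transport}, with a fixed $K$ and with $L\to\infty$.

\medskip
\emph{A common germ.} Let $\ell$ be a line whose segments are all admissible. By Lemma \ref{scales}(2), it has a translate $\ell'\neq\ell$ overlapping it on a length at least $r_L$. Orient $\ell$ so that the overlap has an initial point, and let $\zeta$ be the end of $\ell'$ projecting there.

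Let $\Psi$ represent one of the given elements. By Lemma \ref{transport}, $\Psi\ell$ and $\Psi\ell'$ are leaves of order $L-2c$. They overlap on a length at least $r_{L-2c}$, starting at the projection of $\Psi\zeta$. This point is $(L-2c-1)$-special.

By Lemma \ref{germs}, we can keep a number of the given elements that still tends to infinity, and choose representatives $\Psi_1,\Psi_2,\dots$, so that the germs are one and the same oriented segment $I$. Thus all the $\Psi_a\ell$ contain $I$, with the same orientation, and all the $\Psi_a\zeta$ project to its center. The radius of $I$ is $r_{L-2c-3}$. For fixed $a\geq1$, put $\Theta_a=\Psi_a\Psi_1^{-1}$. Let $H$ be the group generated by the $\Theta_a$ in the ultrapower of $\Aut(F)$.

\medskip
\emph{The order.} Put $m=\lfloor L/2\rfloor$. For a sequence $\xi$ of points of $\partial F$, put $\pos(\xi)=d_{\Psi_1\ell}(\Psi_1\zeta,\xi)$. We say that $\xi$ has \emph{scale} $s(\xi)\in\mathbb Z$ if
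$$r_{m+s(\xi)}\leq\pos(\xi)<r_{m+s(\xi)+1}.$$
If at least one of $\xi,\eta$ has a scale, we write $\xi<\eta$ when $\pos(\eta)-\pos(\xi)\geq r_{m-k}$ for some fixed $k$. Let $\mathbb L$ be the set of sequences that have a scale, two of them being identified if neither is less than the other. It is linearly ordered, and all scales occur. The scale of a class is defined up to $1$.

Apply Lemma \ref{transport} to $\Psi_1^{-1}$ and then to $\Psi_a$, and likewise for $\Theta_a^{-1}$. We see that $\Theta_a^{\pm1}$ changes scales by at most $2c+1$, and preserves the relation $<$. So $H$ preserves $<$ and acts on $\mathbb L$. Each element of $H$ changes scales by a bounded amount.

An inner automorphism in $H$ acts through an isometry of $T$. It sends $\Psi_1\ell$ to a line containing the part of $I$ whose points have a scale. So it translates the positions of points of $\mathbb L$ by a constant. Looking at points of very negative scale, we see that it acts trivially on $\mathbb L$. Hence the action factors through the image $\bar H$ of $H$ in the ultrapower of $\Out(F)$.

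\medskip
{\bf Claim : } There are $\epsilon>0$ and $c'$ such that $|s(\theta^j\xi)-s(\xi)|\geq\epsilon j-c'$ for all $\theta\neq 1$ in $\bar H$, all $\xi\in\mathbb L$ and all $j\geq 1$.

The element $\theta$ is fully irreducible, and moves $T$ and $\varphi^{qL}T$ by a bounded amount. By Corollary \ref{axes}, these two trees are at bounded distance from its axis. So the trees $\varphi^{qk}T$ with $k-m$ bounded are uniformly close to the axis of $\theta$.

Along this axis, $\theta^j$ translates by at least $j\tau$, up to a uniform error. The translation length of $\varphi^q$ is at most $qR$. Hence there is an integer $t$, with $|t|\geq j\tau/(qR)-1$, such that $\theta^{\pm j}\varphi^{qk}T$ is close to $\varphi^{q(k\pm t)}T$ in terms of $n$ and $R$. By Proposition \ref{lip},
$$|\hgt(\theta^{\pm j}z_k)-(k\pm t)|\leq c'' \qquad\hbox{whenever } k-m \hbox{ is bounded.}$$

Put $k=m+s(\xi)$. Choose $\xi'\in\mathbb L$ such that $\xi'$ and $\theta^j\xi'$ have much smaller scales than $\xi$ and $\theta^j\xi$. The segment of $I$ between the projections of $\xi'$ and $\xi$ lies on the axis of a conjugate $z$ of $z_{k+3}$. Let $\Theta\in H$ represent $\theta$. Since $\Theta^j$ preserves $<$, the axis of $\Theta^jz$ contains a subsegment of $I$ of length at least $r_{m+s(\theta^j\xi)-1}$. Therefore $s(\theta^j\xi)-s(\xi)\leq t+c''+4$. The same argument for $\theta^{-j}$ gives $s(\theta^j\xi)-s(\xi)\geq t-c''-4$. This proves the claim.

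\medskip
A non-trivial $\theta\in\bar H$ moves all the points of $\mathbb L$ strictly in the same direction. Indeed, if $\theta\xi\geq\xi$ and $\theta\eta\leq\eta$, an orbit of $\theta$ or of $\theta^{-1}$ stays between $\xi$ and $\eta$, against the claim. So any two elements of $\bar H$ compare in the same way at all points of $\mathbb L$.

Fix $\xi\in\mathbb L$ and $N\geq2$. Number the images $\theta_1,\dots,\theta_N$ of $\Theta_1,\dots,\Theta_N$ so that $\theta_1\xi<\dots<\theta_N\xi$. Let $\theta$ be the least of the elements $\theta_{a+1}\theta_a^{-1}$. Then
$$\theta_1\xi<\theta^{N-1}\theta_1\xi\leq\theta_N\xi.$$
The scales of the two extreme terms differ by at most $4c+2$. For large $N$, this contradicts the claim. \qed

\section{Copies of a group in $\Out(F_n)$.}

In this section $G$ is a one-ended group, with a finite generating set $\mathcal S$. We use the following result.

\begin{theo}(Bowditch \cite{B17})\label{bow}

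Suppose that $G$ is finitely presented. Let $G$ act acylindrically on a geodesic hyperbolic space, every non-trivial element being loxodromic. Then there are $\alpha\in\Aut(G)$ and a point moved by at most $K$ by all elements of $\alpha(\mathcal S)$. The constant $K$ depends only on $G$, on $\mathcal S$, and on the constants of hyperbolicity and acylindricity.
\end{theo}

It remains to turn such a bound in $\FS$ into a bound in $\Out(F)$. Finite presentability is not needed for this.

\begin{prop}\label{fin}
Let $\rho_i:G\to\Out(F)$ be a sequence of embeddings with purely irreducible images. Suppose that there are free trees $x_i$ such that the distances in $\FS$ from $x_i$ to $\rho_i(s)x_i$, for $s\in\mathcal S$, are bounded. Then infinitely many of the $\rho_i$ are conjugate.
\end{prop}

\subsection{Witnesses}

Fix a non-principal ultrafilter. Until the end of the proof of Lemma \ref{descent}, a \emph{tree} is a sequence of free trees, and a \emph{factor} is a sequence of conjugacy classes of factors. Both are taken up to equality almost everywhere, so that a factor has a rank. We write $A\leq B$ if $A_i$ is conjugate into $B_i$ for almost every $i$. The group $G$ acts on trees and factors through the $\rho_i$. By hypothesis, \emph{it acts freely on the set of proper factors}.

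A \emph{witness} for two trees $x,y$ is a factor $A$ such that $\delta_{A_i}(x_i,y_i)$ is unbounded along the ultrafilter. We denote by $W(x,y)$ the set of witnesses. By Lemma \ref{tri},
$$W(x,z)\subset W(x,y)\cup W(y,z).$$

A set of factors is \emph{$r$-small} if there are finitely many factors $C_1,\dots,C_m$ of rank at most $r$ such that each of its members is $\leq C_j$ for some $j$. Only the empty set is $0$-small.

Say that a tree $x$ is \emph{$r$-good} if, for all $s\in\mathcal S$, it is at bounded distance from $sx$ in $\FS$, and $W(x,sx)$ is $r$-small. The same then holds for all elements of $G$.

The tree given in Proposition \ref{fin} is $(n-1)$-good. Indeed, join $x$ to $sx$ by a path of bounded length. By Lemma \ref{bgi}, each witness is elliptic at a vertex of this path. A splitting has at most $n$ conjugacy classes of non-trivial vertex groups, and they are proper factors.

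\subsection{Lowering the rank of the witnesses}

\begin{lemma}\label{descent}
Let $1\leq r\leq n-1$. If there is an $r$-good tree, there is an $(r-1)$-good tree.
\end{lemma}

\pf For a factor $B$ of rank $r$, write $u\approx_Bv$ if the set $\{A\in W(u,v) \mid A\leq B\}$ is $(r-1)$-small. This is an equivalence relation on trees, and the family of these relations is $G$-equivariant.

Suppose that $W(u,v)$ is $r$-small, with factors $C_1,\dots,C_m$ as in the definition. If $B$ is not one of the $C_j$, then $u\approx_Bv$. Indeed, the non-trivial intersections of $B$ with conjugates of $C_j$ are proper free factors of $B$, and they form at most $r$ conjugacy classes. On the other hand, if $u\approx_Bv$ for all $B$ of rank $r$, then $W(u,v)$ is $(r-1)$-small.

\medskip
\emph{Generic classes.} Let $x$ be $r$-good. Say that $B$ \emph{cuts} the edge $(g,gs)$ of the Cayley graph of $G$ if $gx\not\approx_Bgsx$. This forces $g^{-1}B$ to belong to a fixed finite set of factors. Since $G$ acts freely on proper factors, each $B$ cuts finitely many edges. Moreover, the factors that cut some edge form finitely many orbits.

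As $G$ is one-ended, there is a unique class $\Omega_B$ of $\approx_B$ that contains $gx$ for all but finitely many $g$. We have $g\Omega_B=\Omega_{gB}$. For a tree $u$, let $\Bad(u)$ be the set of factors $B$ of rank $r$ such that $u\notin\Omega_B$. Then $\Bad(gu)=g\Bad(u)$.

The set $\Bad(x)$ is finite. Indeed, each of its members cuts some edge, so it meets finitely many orbits. In the orbit of $B$, it contains $gB$ only if $g^{-1}x\notin\Omega_B$, and this holds for finitely many $g$.

A member $B$ of $\Bad(x)$ contains a witness for some pair $gx,gsx$. By Lemma \ref{bgi}, this witness is elliptic in a splitting at bounded distance from $x$. So there is $K$ such that every factor $A\leq B$, for $B\in\Bad(x)$, is within $K$ of $\pi(x)$ in $\FF$.

\medskip
\emph{A tree in all the generic classes.} Fix $g\neq 1$ in $G$, and put $y=g^Nx$ for a large fixed $N$. By Corollary \ref{axes}, the distance from $\pi(x)$ to $\pi(y)$ is at least $N\tau$, up to a uniform error. So we can make it much larger than $K$. In particular, $\Bad(x)$ and $\Bad(y)$ are disjoint.

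On the folding path of Lemma \ref{mono}, choose $z$ such that $\pi(z)$ is far from both $\pi(x)$ and $\pi(y)$, compared with $K$. By Theorem \ref{known}, $z$ is at bounded distance from $x$ in $\FS$. By Lemma \ref{mono},
$$W(z,y)\subset W(x,y).$$

A geodesic of $\FS$ from $z$ to $y$ has bounded length, and stays uniformly close to the corresponding part of the folding path. Its image in $\FF$ therefore stays far from $\pi(x)$. By Lemma \ref{bgi}, no factor contained in a member of $\Bad(x)$ is a witness for $z,y$. In the same way, no factor contained in a member of $\Bad(y)$ is a witness for $z,x$.

Let $B$ have rank $r$. There are three cases.
\begin{itemize}
\item If $B\in\Bad(x)$, then $z\approx_By$ and $y\in\Omega_B$.
\item If $B\in\Bad(y)$, then $z\approx_Bx$ and $x\in\Omega_B$.
\item Otherwise $x$ and $y$ both lie in $\Omega_B$. Then $x\approx_By$, and the inclusion above gives $z\approx_By$.
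\end{itemize}

Thus $\Bad(z)$ is empty, and so is $\Bad(sz)$ for $s\in\mathcal S$. This gives $z\approx_Bsz$ for all $B$ of rank $r$. The set $W(z,sz)$ is $r$-small, since it is contained in $W(z,y)\cup W(y,sy)\cup W(sy,sz)$. It is therefore $(r-1)$-small, and $z$ is $(r-1)$-good. \qed

\subsection{End of the proof}

{\it Proof of Proposition \ref{fin} : } By Lemma \ref{descent}, there is a $0$-good tree $(x_i)$. So there is $k$ such that, for almost every $i$,
$$\delta_A(x_i,\rho_i(s)x_i)<k$$
for all $s\in\mathcal S$ and all factors $A$ of $F$. Otherwise, a sequence of factors with growing depths would be a witness.

There are finitely many $\Out(F)$-orbits of free trees. After conjugating the $\rho_i$, we may assume that $x_i$ is a fixed tree $x_0$ for almost every $i$. By Lemma \ref{proper}, the trees $\rho_i(s)x_0$ lie in a finite set. The stabilizer of $x_0$ is finite, so the elements $\rho_i(s)$ lie in a finite set too. \qed

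\noindent{\it Proof of Theorem \ref{main} : } Suppose that there are embeddings $\rho_i:G\to\Out(F)$ with purely irreducible, pairwise non-conjugate images. By Corollary \ref{axes} and Theorem \ref{acyl}, the resulting actions on $\FS$ satisfy the hypotheses of Theorem \ref{bow}, with constants independent of $i$. After precomposing each $\rho_i$ with an automorphism of $G$, the generators move some point of $\FS$ by a bounded amount. Every point is uniformly close to a free tree. Proposition \ref{fin} then gives a contradiction. \qed

\section{Appendix : Images of groups with property (FA).}

We prove Theorem \ref{counter}, with an argument in the style of Culler and Vogtmann \cite{CV}.

\begin{lemma}\label{FA}
Let a group be generated by an element $w$ and a subgroup $K$ with property (FA). Assume that $K$ is generated by elements $k$ such that $kwk^{-1}$ commutes with $w$. Assume also that $w$ lies in the normal closure of a perfect subgroup of $K$. Then the group has property (FA).
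\end{lemma}

\pf Consider an action on a tree. If $w$ is hyperbolic, the given generators of $K$ preserve its axis, and so does the whole group. The perfect subgroup acts trivially on this line, hence so does $w$, which is absurd. So $w$ is elliptic.

Suppose that the fixed subtrees of $K$ and $w$ are disjoint. Let $e$ be the first edge of the segment from the former to the latter. Commuting elliptic elements have a common fixed point, so each of the given generators fixes $e$. Then $K$ fixes $e$, a contradiction. \qed

Let $n\geq4$, and write $F=A*\langle b\rangle$, where $A$ has basis $a_1,\dots,a_{n-1}$. We describe automorphisms by the basis elements they move. The group $\Aut(A)$ has property (FA) \cite{CV}. Its subgroup of determinant one is perfect \cite{Ger}, and contains $\alpha:a_1\mapsto a_1a_2$. Put $\iota:b\mapsto b^{-1}$ and $u_j:b\mapsto ba_j$. Let
$$P=\langle\Aut(A),\iota,u_2\rangle\cong(A\times A)\rtimes(\Aut(A)\times\mathbb Z/2).$$
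This group is finitely presented.

Lemma \ref{FA} applies to $P$, with $K=\Aut(A)\times\langle\iota\rangle$ and $w=u_2$. Indeed $u_2=u_1^{-1}\alpha u_1\alpha^{-1}$. Also, the elements of $\iota\Aut(A)$ generate $K$, and they conjugate $u_2$ to left multiplications of $b$, which commute with $u_2$. So $P$ has property (FA).

For a prime $t$, put $v_t:a_1\mapsto a_1b^t$. Let $\mathcal K$ be the generating set of $P$ consisting of the signed permutations of the $a_i$, of $\iota$, of $a_2\mapsto a_2a_3$, and of $u_2\kappa$, where $\kappa$ inverts $a_1$. For $k\in\mathcal K$, the conjugate $kv_tk^{-1}$ is one of
$$a_j\mapsto a_jb^{\pm t},\qquad a_j\mapsto b^{-t}a_j,\qquad a_1\mapsto(ba_2)^{-t}a_1 .$$
Each of them commutes with $v_t$. If $\sigma$ exchanges $a_1$ and $a_2$, and $\beta=\sigma v_t\sigma^{-1}$, we also have $v_t=\alpha^{-1}\beta\alpha\beta^{-1}$.

Let $G$ be the quotient of $P*\langle v\rangle$ by these finitely many relations, with $v$ in place of $v_t$. It is finitely presented, and has property (FA) by Lemma \ref{FA}. For each $t$, sending $v$ to $v_t$ defines a morphism $G\to\Out(F)$.

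The image of this morphism in ${\rm GL}_n(\mathbb Z)$ contains the $t$-th powers of all elementary matrices, so it has finite index \cite{Tits}. Modulo $t$, it preserves the hyperplane spanned by the $a_i$, so this index tends to infinity with $t$. Infinitely many of the images in $\Out(F)$ are therefore pairwise non-conjugate.

Finally, take a matrix of ${\rm GL}_n(\mathbb Z)$ whose positive powers all have irreducible characteristic polynomial, such as the companion matrix of a Pisot unit of degree $n$. Each image contains an element inducing a positive power of this matrix, and such an element is fully irreducible. This proves Theorem \ref{counter}. $\square$

\end{document}
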